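\documentclass[12pt]{article}

\usepackage{amsfonts,amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NN}{\overline{\mathbb{N}}}
\newcommand{\lam}{\lambda}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\In}{\operatorname{in}}
\newcommand{\Out}{\operatorname{out}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Structural stability of an invariant set\\ does not imply hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For any $r>2$ and any closed manifold of dimension at least three, we
construct a smooth diffeomorphism with a transitive invariant Cantor
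set that has dense periodic points, is $C^r$ structurally stable, and
is not hyperbolic. On this set, the linearized conjugacy equation has
a bounded solution for every smooth right-hand side.
\end{abstract}

\section{Introduction}

A hyperbolic set survives small perturbations: any diffeomorphism
close to the given one has a nearby invariant set with the same
topological dynamics (see, for example, \cite{KH}). One of the main
problems of the theory of structural stability is whether anything
other than hyperbolicity can produce such persistence.

For the dynamics on the whole manifold, Palis and Smale \cite{PS}
conjectured that $C^r$ structural stability forces hyperbolicity.
Ma\~n\'e \cite{Mane88} proved this for $r=1$. Semilocal statements of
the same kind are known in the $C^1$ topology for invariant manifolds
\cite{Mane78} and for chain classes of codimension one \cite{WW}.
These results rest on $C^1$ perturbation techniques which are not
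available for $r\geq2$; the situation in higher smoothness is
discussed in \cite{Berger,Pujals}.

Another way to obtain hyperbolicity is to assume a linear estimate.
Guckenheimer \cite{Guck}, Franks \cite{Franks73}, and Ma\~n\'e
\cite{Mane77} treated the case in which the displacement under the
conjugacy is bounded by a multiple of the $C^0$ size of the
perturbation.

We study the semilocal form of the problem of Palis and Smale. Let
$\Lambda$ be a compact invariant set with dense periodic points.
Assume that $\Lambda$ has a topologically conjugate continuation for
every $C^r$-small perturbation and that none of its periodic orbits
loses hyperbolicity. Must $\Lambda$ be a hyperbolic set? For $r=1$, the
lemma of Franks \cite{Franks71} shows at least that the Lyapunov
exponents of the periodic orbits are bounded away from zero, and this
is where the proof of the $C^1$ stability conjecture begins.

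The classical examples of robust nonhyperbolicity \cite{AS,New,BD} do
not answer this question. They produce a tangency or a cycle for
every perturbation, but the orbits involved change with the
perturbation. The same is true of the construction of measures with
zero exponent in \cite{GIKN}.

We prove that the answer is negative for every $r>2$ and in every
dimension $m\geq3$. Our set is transitive and contains saddles of
different indices, and the exponents of its periodic orbits accumulate
at zero. Nevertheless, the conjugacy depends on the perturbation in a
Lipschitz way. We are not aware of an earlier published example of
this kind for any $r$.

The result has two limitations. It does not cover $r=2$. Also, we
assert neither that the set is locally maximal nor that the
diffeomorphism is structurally stable on the whole manifold, so the
global conjecture is not decided here. What the example shows is that,
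for $r>2$, hyperbolicity of a set cannot be deduced from the
persistence of its own orbits.

The diffeomorphism is a step skew product over a horseshoe, as in
\cite{GIKN,DG}. Its orbits repeat every long segment twice with
opposite orientations of the central direction, so that the errors
cancel. This principle is familiar in physics as the spin echo
\cite{Hahn} and, in recursive form, as concatenated dynamical
decoupling \cite{KL}. A reflection cannot cancel an error in a
multiplier. We deal with this by an exponential map, which converts
such an error into a translation.

\section{Main result}

Throughout, $M$ is a closed smooth Riemannian manifold of dimension
$m$. We write $\|\cdot\|_s$ for the $C^s$ norm (the H\"older norm if
$s$ is not an integer) and $[\,\cdot\,]_\gamma$ for the H\"older
seminorm. For maps of $M$, these norms refer to a fixed finite atlas
and a fixed embedding of $M$ into a Euclidean space.

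We call a compact invariant set $\Lambda$ of a diffeomorphism $f$
{\em $C^r$ structurally stable} if there are a $C^r$ neighborhood
$\UU$ of $f$ and continuous injections $h_g:\Lambda\to M$, $g\in\UU$,
depending continuously on $g$, such that $h_f$ is the inclusion,
$$
g\circ h_g=h_g\circ f\quad\mbox{on }\Lambda,
$$
and all periodic orbits of $g$ in $h_g(\Lambda)$ are hyperbolic. The
last condition excludes trivial examples such as an elliptic fixed
point.

\begin{theorem}\label{thm}
Let $m\geq3$ and $2<r<3$. There exist a $C^\infty$ diffeomorphism $f$
of $M$ and an invariant Cantor set $\Lambda$ such that:
\begin{itemize}
\item[(1)] $f|_\Lambda$ is transitive and has dense periodic points;
\item[(2)] $\Lambda$ is $C^r$ structurally stable, and, for some $L>0$,
$$
\dist(h_g(p),h_{g'}(p))\leq L\|g-g'\|_{r-1},\quad p\in\Lambda,\ g,g'\in\UU;
$$
\item[(3)] for every $g\in\UU$, the set $h_g(\Lambda)$ contains fixed
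points with stable dimensions $m-1$ and $m-2$ and is not hyperbolic;
\item[(4)] the Lyapunov exponents of the periodic orbits of $f$ in
$\Lambda$ accumulate at zero.
\end{itemize}
\end{theorem}

\begin{remark}
The set $\Lambda$ is also $C^s$ structurally stable for every
$s\in[r,\infty]$, so all exponents greater than 2 are covered.
Moreover, $h_g(\Lambda)$ is a structurally stable nonhyperbolic set
of $g$ for every $g$ in the open set $\UU$.
\end{remark}

By the theorems of Pliss \cite{Pliss} and Ma\~n\'e \cite{Mane77}, a
diffeomorphism satisfies Axiom A if, along each of its orbits, the
variational equation with an arbitrary bounded right-hand side has a
bounded solution (see \cite{PT}). On an invariant set, smooth
right-hand sides do not suffice to detect hyperbolicity.

\begin{corollary}\label{cor}
For the nonhyperbolic set $\Lambda$ of Theorem \ref{thm} there is a
constant $L'$ with the following property. If $Y$ is a $C^\infty$
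vector field on $M$ and $\{p_k\}$ is an orbit of $f$ in $\Lambda$, then
the equation
\begin{equation}\label{lin}
v_{k+1}=Df(p_k)v_k+Y(p_{k+1}),\quad k\in\Z,
\end{equation}
has a solution with $|v_k|\leq L'\|Y\|_{r-1}$ for all $k$.
\end{corollary}

\begin{proof}[Proof of the corollary]
We linearize the Lipschitz estimate, as is done for shadowing in
\cite{PT}. Let $Y^t$ be the flow of $Y$. Put $g_t=Y^t\circ f$ and
$v_k^t=t^{-1}\exp_{p_k}^{-1}h_{g_t}(p_k)$. By statement (2),
$|v_k^t|\leq L'\|Y\|_{r-1}+o(1)$ as $t\to0$, where $L'$ does not depend
on $Y$. The conjugacy relation shows that, for each $k$, the vectors
$v_k^t$ satisfy (\ref{lin}) up to $o(1)$. It remains to take the limit
along a diagonal subsequence.
\end{proof}

We turn to the theorem and write $r=2+\gamma$. The only analytic tool
that we need is the following form of the implicit function theorem.

Let $B$ and $B'$ be products of closed Euclidean balls. Let $Z(z,\eta)$
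and $\Phi(z,\eta)$ be $C^\infty$ maps defined for $z\in B$ and
$\eta\in\R^l$, $|\eta|\leq\eta_0$, where $Z$ takes values in $B'$. Put
$A(z)=\partial_\eta\Phi(z,0)$.

\begin{proposition}\label{prop}
There are $\delta_0,K>0$, depending only on $r$, the domains, and a
bound for the $C^5$ norms of $Z$ and $\Phi$, with the following
property. Let $\omega,\omega':B'\to\R^l$ satisfy
$\|\omega\|_r,\|\omega'\|_r\leq\delta\leq\delta_0$. Then the equation
$\eta=\omega(Z(z,\eta))$ has a unique solution $\eta_\omega(z)$, and the
maps $Z_\omega=Z(\cdot,\eta_\omega)$ and
$\Phi_\omega=\Phi(\cdot,\eta_\omega)$ satisfy
\begin{gather}
\|Z_\omega-Z_0\|_r\leq K\|\omega\|_r,\qquad
\|Z_\omega-Z_{\omega'}\|_{r-1}\leq K\|\omega-\omega'\|_{r-1},\label{p1}\\
\|\Phi_\omega-\Phi_0-A\,(\omega\circ Z_\omega)\|_r\leq K\delta\|\omega\|_r,\label{p2}\\
\|\Phi_\omega-\Phi_{\omega'}-A\,((\omega-\omega')\circ Z_\omega)\|_{r-1}
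\leq K\delta\|\omega-\omega'\|_{r-1}.\label{p3}
\end{gather}
\end{proposition}

\begin{proof}
For small $\delta$, the right-hand side of the equation is a
contraction in $\eta$. Its fixed point is of class $C^2$ in $z$, and
$$
D\eta_\omega=(I-D\omega(Z)\,\partial_\eta Z)^{-1}D\omega(Z)\,\partial_zZ .
$$
Differentiating once more, we get $\|\eta_\omega\|_r\leq K\|\omega\|_r$.
Next,
$$
\eta_\omega-\eta_{\omega'}=(\omega-\omega')\circ Z_\omega
+R_1(\eta_\omega-\eta_{\omega'}),
$$
where $R_1$ is the average of $D\omega'(Z)\,\partial_\eta Z$ over the
segment joining $\eta_{\omega'}$ and $\eta_\omega$. Hence
$\|R_1\|_{r-1}\leq K\delta$, and (\ref{p1}) follows. Finally,
$$
\Phi(z,\eta)-\Phi(z,\eta')=(A(z)+R_2(z,\eta,\eta'))(\eta-\eta'),
$$
where $R_2$ is smooth and $R_2(z,0,0)=0$. Thus
$\|R_2(\cdot,\eta_\omega,\eta_{\omega'})\|_r\leq K\delta$, which gives
(\ref{p2}) and (\ref{p3}).
\end{proof}

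Let us construct $f$. We write points of $\R^m$ as
$z=(u,x,y)\in\R\times\R\times\R^{m-2}$ and use the norm
$|z|=\max(|u|,|x|,|y|)$. Superscripts $u,x,y$ denote components of
maps. The construction depends on a small number $\lam>0$, and we put
$\theta=\lam^2$. The letter $c$ denotes constants depending only on $m$
and $\gamma$, while $K$ denotes constants that may also depend on
$\lam$ and on the choice of coordinates.

Consider the five functions
\begin{gather*}
\varphi_0(x)=x,\qquad \varphi_1(x)=e^{\lam x},\qquad \varphi_2(x)=-x,\\
\varphi_3(x)=\lam^{-1}\log(-x),\qquad \varphi_4(x)=\lam x
\end{gather*}
on the intervals $I_3=[-e^{3\lam},-e^{-3\lam}]$ and $I_\alpha=[-3,3]$,
$\alpha\neq3$. Note that
\begin{equation}\label{id}
\varphi_3\circ\varphi_2\circ\varphi_1(x)=x.
\end{equation}
Fix, independently of $\lam$, five distinct numbers $a_\alpha$ and five
distinct points $b_\alpha\in\R^{m-2}$ with
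$|a_\alpha|,|b_\alpha|\leq1/4$. Choose orthogonal matrices $J_\alpha$
with $\det J_\alpha=\operatorname{sign}\varphi_\alpha'$. On the block
$$
\Pi_\alpha=\{|u-a_\alpha|\leq3\theta,\ x\in I_\alpha,\ |y|\leq2\},
\quad \alpha=0,\dots,4,
$$
set
$$
f(u,x,y)=\big((u-a_\alpha)/\theta,\ \varphi_\alpha(x),\ b_\alpha+\theta J_\alpha y\big).
$$
For small $\lam$, these are orientation preserving embeddings of
disjoint convex sets with disjoint images. By the disk theorem
\cite[Chapter 8]{Hirsch}, they extend to a compactly supported
$C^\infty$ diffeomorphism of $\R^m$. Identifying $\R^m$ with a chart,
we obtain a diffeomorphism $f$ of $M$.

We describe orbit segments in cross form (see \cite{SSTC}), that is, by
the final value of $u$ and the initial values of $x$ and $y$. For a map
$V$ with values in $\R^m$ and a point $z=(u,x,y)$, put
$$
\In(V,z)=(V^u(z),x,y),\qquad \Out(V,z)=(u,V^x(z),V^y(z)).
$$
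For $g$ close to $f$ there are maps $G_\alpha$ on
$B_\alpha=\{|u|\leq2,\ x\in I_\alpha,\ |y|\leq2\}$ such that
\begin{equation}\label{cross}
\In(G_\alpha,z)\in\Pi_\alpha,\qquad g(\In(G_\alpha,z))=\Out(G_\alpha,z).
\end{equation}
For $g=f$ they are
$\bar G_\alpha(z)=(a_\alpha+\theta u,\varphi_\alpha(x),b_\alpha+\theta J_\alpha y)$.
In general, we take $G_\alpha=\Phi_\omega$ in Proposition \ref{prop}
with $\omega=(g-f)|_{\Pi_\alpha}$,
$$
Z=(a_\alpha+\theta(u-\eta^u),x,y),\qquad
\Phi=\bar G_\alpha(z)+(-\theta\eta^u,\eta^x,\eta^y).
$$
If $G'_\alpha$ corresponds to another diffeomorphism $g'$, then
\begin{equation}\label{G}
\|G_\alpha-\bar G_\alpha\|_r\leq K\|g-f\|_r,\qquad
\|G_\alpha-G'_\alpha\|_{r-1}\leq K\|g-g'\|_{r-1}.
\end{equation}

Now we define a doubling operator on maps $V:B\to\R^m$, where
$$
B=\{|u|\leq1,\ |x|\leq2,\ |y|\leq1\}.
$$
Put $(H_1,\dots,H_5)=(G_1,V,G_2,V,G_3)$. Given $z\in B$, we look for
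points $X_j=(u_j,x_j,y_j)$, $0\leq j\leq5$, such that
$\xi_j=(u_j,x_{j-1},y_{j-1})$ lies in the domain of $H_j$ and
\begin{equation}\label{sys}
(u_5,x_0,y_0)=z,\qquad (u_{j-1},x_j,y_j)=H_j(\xi_j),\quad 1\leq j\leq5.
\end{equation}
If there is a unique solution for each $z$, we set
$$
T_gV(z)=(u_0,x_5,y_5),\qquad \zeta^0(z)=\xi_2,\qquad \zeta^1(z)=\xi_4.
$$
Thus $\zeta^0$ and $\zeta^1$ map $B$ into $B$. Since
$X_{j-1}=\In(H_j,\xi_j)$ and $X_j=\Out(H_j,\xi_j)$, relations
(\ref{cross}) give
\begin{equation}\label{steps}
\begin{aligned}
g(\In(T_gV,z))&=\In(V,\zeta^0(z)),\\
g(\Out(V,\zeta^0(z)))&=\In(V,\zeta^1(z)),\\
g(\Out(V,\zeta^1(z)))&=\Out(T_gV,z).
\end{aligned}
\end{equation}
The three arguments of $g$ lie in $\Pi_1$, $\Pi_2$, and $\Pi_3$,
respectively.

Let $\WW$ be the compact family of maps $W(z)=(W^u(u),x,W^y(y))$, where
$W^u$ and $W^y$ are affine, have Lipschitz constants at most $\theta$,
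and are bounded by $1/2$ on $B$. For $g=f$ and $V=W\in\WW$, system
(\ref{sys}) is solved by computing the $x_j,y_j$ forward and the $u_j$
backward. Each $\xi_j$ then lies in the interior of the corresponding
domain. We denote the resulting maps $\zeta^i$ by $\bar\zeta^i$. They
have the form
\begin{equation}\label{model}
\bar\zeta^i(z)=\big(\ell_i(u),\ (-1)^ie^{\lam x},\ \ell_i'(y)\big),
\end{equation}
where $\ell_i,\ell_i'$ are affine with Lipschitz constants at most
$\theta$. By (\ref{id}), $T_f$ maps $\WW$ into itself, and it is a
$2\theta$-contraction of $\WW$ in the uniform norm. Hence the maps
$W_0=\bar G_0|_B$, $W_{k+1}=T_fW_k$ converge (in every norm) to a fixed
point $W_\infty$. Let $\bar\zeta^i_k$ correspond to $W_k$. Here $k$
runs over the compact set $\NN=\{0,1,2,\dots,\infty\}$, and
$\infty\pm1=\infty$.

The theorem will follow from the fact that this convergence survives
perturbation.

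\begin{lemma}\label{lem1}
If $\lam$ is small enough, then there is a $C^r$ neighborhood $\UU$ of
$f$ with the following property. For $g\in\UU$ there exist maps $V_k$,
$k\in\NN$, such that $V_0=G_0|_B$ and $V_{k+1}=T_gV_k$. These maps and
the corresponding maps $\zeta_k^0,\zeta_k^1$ satisfy:
\begin{itemize}
\item[(a)] the norms $\|G_\alpha-\bar G_\alpha\|_1$, $\|V_k-W_k\|_1$,
and $\|\zeta^i_k-\bar\zeta^i_k\|_1$ do not exceed $\lam^3$;
\item[(b)] $V_k\to V_\infty$ and $\zeta^i_k\to\zeta^i_\infty$ uniformly;
\item[(c)] if $g$ is replaced by $g'\in\UU$, then $V_k$ and $\zeta^i_k$
change by at most $K\|g-g'\|_{r-1}$ in the uniform norm, where $K$ does
not depend on $k$.
\end{itemize}
\end{lemma}

Let us first deduce the theorem from this lemma.

\begin{proof}[Proof of Theorem \ref{thm}]
{\em Step 1. A symbolic model.} Consider all finite or infinite words
$w=w_1w_2\dots$ in the symbols $0,1$, including the empty word
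$\emptyset$. Completing finite words by infinitely many copies of a
third symbol, we make this set a compact space on which the length
$|w|\in\NN$ is continuous. A {\em path} is a sequence
$\nn\in\NN^{\Z}$ such that $n_{i+1}\leq n_i+1$ and $n_i\leq n_{i+1}+1$
for all $i$. Its terms are either all finite or all infinite. Let
$\sigma$ be the left shift on paths. Put
$$
\Sigma'=\{(k,w,\nn):\ k\in\NN,\ k+|w|=n_0\},\qquad
\Sigma=\{+,-\}\times\Sigma'.
$$
These spaces are compact and totally disconnected. Define
$S:\Sigma\to\Sigma$ by the following rules, each of which carries a
label:
$$
\begin{array}{lll}
\mbox{label }0:&(+,0,w,\nn)\mapsto(-,0,w,\nn),&\\
\mbox{label }1:&(+,k,w,\nn)\mapsto(+,k-1,0w,\nn),&k\geq1,\\
\mbox{label }2:&(-,k,0w,\nn)\mapsto(+,k,1w,\nn),&\\
\mbox{label }3:&(-,k,1w,\nn)\mapsto(-,k+1,w,\nn),&\\
\mbox{label }4:&(-,n_0,\emptyset,\nn)\mapsto(+,n_1,\emptyset,\sigma\nn).&
\end{array}
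$$
Both the domains and the images of these rules partition $\Sigma$ into
open and closed sets, so $S$ is a homeomorphism.

Let $k$ be finite. By induction on $k$, the point $(+,k,w,\nn)$ reaches
$(-,k,w,\nn)$ in $t_k=2^{k+2}-3$ steps, none of which has label 4. On
the way it visits all the points $(\pm,k-|w'|,w'w,\nn)$ with
$|w'|\leq k$. Therefore every orbit in the set
$\Sigma_0=\{n_0<\infty\}$ meets the set of points
$(+,n_0,\emptyset,\nn)$, and the return map to the latter set is the
shift on paths with finite terms. This shift has a dense forward orbit,
dense periodic points, and no isolated points. Hence the same is true
of $S|_{\Sigma_0}$.

The set $\Sigma_0$ is dense in $\Sigma$. Indeed, given a point with
$n_0=\infty$, replace $k$ by $\min(k,j)$, keep at most $j$ first symbols
of $w$, take the appropriate constant path, and let $j\to\infty$. Thus
$\Sigma$ is a Cantor set, and $S$ is transitive and has dense periodic
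points.

The only periodic points outside $\Sigma_0$ are the fixed points
$$
P=(+,\infty,000\dots,\nn),\qquad Q=(-,\infty,111\dots,\nn),
\qquad n_i\equiv\infty.
$$
Indeed, if $k<\infty$ and $|w|=\infty$, then $k$ is unbounded along the
forward orbit. If $k=\infty$, then the sign $+$, once it appears, never
changes, so a periodic orbit uses only label 1 or only label 3.

{\em Step 2. A map from $\Sigma$ to $M$.} Fix $g\in\UU$. For a path
$\nn$, consider the following equations for points
$z_i=(u_i,x_i,y_i)\in B$:
\begin{equation}\label{top}
(u_i,x_{i+1},y_{i+1})=
G_4\big(V^u_{n_{i+1}}(z_{i+1}),\,V^x_{n_i}(z_i),\,V^y_{n_i}(z_i)\big),
\quad i\in\Z.
\end{equation}
By (a), the right-hand sides define a map of $B^{\Z}$ into itself with
Lipschitz constant at most $4\lam$ in the supremum norm. Its fixed
point $\{z_i(\nn)\}$ consists of interior points of $B$, and
$z_i(\sigma\nn)=z_{i+1}(\nn)$. By (b), each coordinate of each
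successive approximation is continuous in $\nn$. Hence $z_i(\nn)$ is
continuous in $\nn$. By (\ref{cross}), equations (\ref{top}) imply that
\begin{equation}\label{step4}
\Out(V_{n_i},z_i)\in\Pi_4,\qquad
g(\Out(V_{n_i},z_i))=\In(V_{n_{i+1}},z_{i+1}).
\end{equation}

Next, define $z:\Sigma'\to B$ by
\begin{equation}\label{rec}
z(n_0,\emptyset,\nn)=z_0(\nn),\qquad
z(k,iw,\nn)=\zeta^i_k\big(z(k+1,w,\nn)\big),\quad i=0,1.
\end{equation}
The maps $\zeta^i_k$ are $3\lam$-Lipschitz and depend continuously on
$k\in\NN$. Thus (\ref{rec}) is the fixed point equation of a
contraction of $C(\Sigma',B)$, and it has a unique continuous solution.
Set
\begin{align*}
\pi_g(+,k,w,\nn)&=\In(V_k,z(k,w,\nn)),\\
\pi_g(-,k,w,\nn)&=\Out(V_k,z(k,w,\nn)).
\end{align*}
The map $\pi_g$ is continuous. Relations (\ref{cross}) for $\alpha=0$,
(\ref{steps}), and (\ref{step4}) show that it takes points with label
$\alpha$ into $\Pi_\alpha$ and that $g\circ\pi_g=\pi_g\circ S$. Applying
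(c) and (\ref{G}) to the two contractions above, we get
\begin{equation}\label{lip}
\sup|\pi_g-\pi_{g'}|\leq K\|g-g'\|_{r-1}.
\end{equation}

{\em Step 3. The map $\pi_g$ is injective.} Assume that two points of
$\Sigma$ have the same image. Since the blocks are disjoint, their
orbits have the same sequence of labels. The current label determines
the sign. For the sign $+$, the number $k$ is the length of the run of
labels 1 that starts at the current time. For the sign $-$, it is the
length of the run of labels 3 that immediately precedes it. So our
points are $(\pm,k,w,\nn)$ and $(\pm,k,w',\nn')$, with the same sign and
the same $k$.

Suppose that $w\neq w'$. Call a pair of points of $B$ {\em separated}
if their difference $\Delta z=(\Delta u,\Delta x,\Delta y)$ satisfies
$0<|\Delta z|\leq8|\Delta x|$. Each $\zeta^i_l$ takes separated pairs to
separated pairs. Indeed, by (\ref{model}) and (a), the $x$-coordinates
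of the images differ by at least
$(\lam/2-8\lam^3)|\Delta x|$, while the other coordinates differ by at
most $16\lam^2|\Delta x|$.

Delete the longest common prefix of $w$ and $w'$. The remaining words
belong to two different classes among the following three: words
starting with 0, words starting with 1, and the empty word. For these
classes, the $x$-coordinate of $z$ is within $1/4$ of $1$, $-1$, and
$0$, respectively. Since $B$ has diameter 4, the corresponding values
of $z$ are separated. By (\ref{rec}), so are $z(k,w,\nn)$ and
$z(k,w',\nn')$. In particular, their $x$-coordinates differ. Since
$V_k^x-x$ is $\lam^3$-Lipschitz, the values of $V_k^x$ at these points
differ as well. This contradicts the equality of the images.

Thus $w=w'$ and $n_0=n_0'$. If $n_0=\infty$, then $\nn=\nn'$. Otherwise,
the numbers $t_{n_i}$ are read from the gaps between successive labels
4, and again $\nn=\nn'$.

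{\em Step 4. Periodic orbits.} Put $\Lambda=\pi_f(\Sigma)$ and
$h_g=\pi_g\circ\pi_f^{-1}$. We have $|\varphi_1'|\leq2\lam$ and
$|\varphi_3'|\geq1/(2\lam)$. Hence, after $\UU$ is reduced if
necessary, the fixed points $\pi_g(P)\in\Pi_1$ and $\pi_g(Q)\in\Pi_3$
are hyperbolic with stable dimensions $m-1$ and $m-2$. The stable
dimension is constant on a transitive hyperbolic set, so (3) holds.

Any other periodic orbit in $\pi_g(\Sigma)$ corresponds to a periodic
path $\nn$ with finite terms. If it is not hyperbolic, then it carries
a nonzero tangent vector with a bounded two-sided $Dg$-orbit. By
(\ref{steps}) and induction, for finite $k$ the map
$$
z\mapsto(\In(V_k,z),\Out(V_k,z))
$$
embeds the interior of $B$ onto an open subset of the graph of
$g^{t_k}$. Therefore the vectors of our $Dg$-orbit at the points
$\In(V_{n_i},z_i)$ and $\Out(V_{n_i},z_i)$ come from a tangent vector
$\dot z_i$ at $z_i$. The sequence $\{\dot z_i\}$ is bounded and nonzero.
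The same argument for $G_4$ shows that it satisfies the linearization
of (\ref{top}). This is impossible, since the linearized operator has
norm at most $4\lam<1$. Together with Steps 1--3, this proves (1) and
(2).

Finally, for $g=f$ the constant path $n_i\equiv n$ gives an orbit of
period $2^{n+2}-2$. Since $W_n^x=x$, its multiplier in the
$x$-direction is $\varphi_4'=\lam$. This proves (4).
\end{proof}

Lemma \ref{lem1} rests on an estimate for a single application of
$T_g$. Composition loses a derivative, so we prove contraction in
$C^{r-1}$ and only boundedness in $C^r$.

\begin{lemma}\label{lem2}
If $\lam$ is small enough, then there exist $\delta,K>0$, a $C^r$
neighborhood $\UU_0$ of $f$, and a norm $N$ on $C^{r-1}(B,\R^m)$
equivalent to the standard one, with the following property. Let
$g,g'\in\UU_0$, $W\in\WW$, and $\|V-W\|_r,\|V'-W\|_r\leq\delta$. Then
$T_gV$ and $T_{g'}V'$ are defined, and
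\begin{gather}
N(T_gV-T_{g'}V')\leq\tfrac12N(V-V')+K\|g-g'\|_{r-1},\label{low}\\
\|T_gV-T_fW\|_r\leq\tfrac12\|V-W\|_r+KN(V-W)+K\|g-f\|_r.\label{high}
\end{gather}
The maps $\zeta^i$, $\zeta'^{\,i}$, and $\bar\zeta^i$ corresponding to
$(g,V)$, $(g',V')$, and $(f,W)$ satisfy
\begin{equation}\label{zeta}
\|\zeta^i-\bar\zeta^i\|_r\leq\lam^3,\qquad
\|\zeta^i-\zeta'^{\,i}\|_0\leq K\big(N(V-V')+\|g-g'\|_{r-1}\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $H_j=\bar H_j+\omega_j$, where
$(\bar H_1,\dots,\bar H_5)=(\bar G_1,W,\bar G_2,W,\bar G_3)$. First
replace the maps $\omega_j$ by small constant vectors $\eta_j$. System
(\ref{sys}) is then still solved by computing the $x_j,y_j$ forward and
the $u_j$ backward. This gives smooth maps
$$
Z(z,\eta)=(\xi_1,\dots,\xi_5),\qquad \Phi(z,\eta)=(u_0,x_5,y_5),
$$
with bounds uniform in $W\in\WW$. The actual system is equivalent to
the equations $\eta_j=\omega_j(\xi_j(z,\eta))$, so Proposition
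\ref{prop} applies. We choose $\lam$ first, then $\delta$, and then
$\UU_0$ so that $\|G_\alpha-\bar G_\alpha\|_r\leq\delta$. For small
$\delta$, the system has a unique solution, and (\ref{p1}) and
(\ref{G}) give (\ref{zeta}). In particular, by (\ref{model}),
\begin{equation}\label{dz}
\|D\zeta^i\|_0\leq3\lam,\qquad
\|\partial_{u,y}\zeta^i\|_0\leq2\lam^2,\qquad
\|D^2\zeta^i\|_0\leq3\lam^2 .
\end{equation}

Let $A_j=\partial_{\eta_j}\Phi(\cdot,0)$. The contribution of $V$ to the
linear terms in (\ref{p2}) and (\ref{p3}) is given by the operator
$$
\mathcal{L}E=A_2\,(E\circ\zeta^0)+A_4\,(E\circ\zeta^1).
$$
The matrices $A_2$ and $A_4$ are block diagonal. Their $u$- and
$y$-blocks are constant and have norms at most $\theta$. To find the
$x$-blocks, note that
$$
x_5=\varphi_3\big(-(e^{\lam x}+\eta_1^x+\eta_2^x)+\eta_3^x+\eta_4^x\big)+\eta_5^x .
$$
Hence, for $\psi=E^x$ and $\tilde\psi=(\mathcal{L}E)^x$,
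\begin{equation}\label{key}
\tilde\psi=\rho\,\Delta,\qquad\mbox{where}\quad
\rho=\frac1{\lam e^{\lam x}},\quad
\Delta=\psi\circ\zeta^0-\psi\circ\zeta^1 .
\end{equation}
This formula explains the construction. If $\zeta^i=\bar\zeta^i$, then
constants are mapped to zero, while $\psi=x$ is mapped to the constant
$2/\lam$.

Introduce the seminorms
\begin{gather*}
s_0=\|\psi\|_0,\qquad s_1=\|\partial_x\psi\|_0,\qquad
s_2=\|\partial_{u,y}\psi\|_0+[D\psi]_\gamma,\\
s_3=\|E^u\|_{r-1}+\|E^y\|_{r-1}
\end{gather*}
of $E$, and put $s=s_1+s_2$. Denote the same seminorms of
$\mathcal{L}E$ by $\tilde s_0,\dots,\tilde s_3$. Clearly,
$\tilde s_3\leq c\theta s_3$. The mean value theorem and (\ref{dz})
give
$$
\|\Delta\|_0\leq cs,\quad \|D\Delta\|_0\leq c\lam s,\quad
\|\partial_{u,y}\Delta\|_0\leq c\lam^2s,\quad
[D\Delta]_\gamma\leq c\lam^{1+\gamma}s.
$$
We also have
\begin{equation}\label{der}
D\tilde\psi=\rho\,D\Delta-e^{-\lam x}\Delta\,dx,
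\end{equation}
where $|\rho|\leq c/\lam$, $[\rho]_\gamma\leq c$, and
$[e^{-\lam x}]_\gamma\leq c\lam$. It follows that
$$
\tilde s_0\leq cs/\lam,\qquad \tilde s_2\leq c\lam^\gamma s.
$$

In the estimate of $\tilde s_1$, the two terms of (\ref{der}) nearly
cancel. By (\ref{model}) and (\ref{zeta}),
$\rho\,\partial_x\zeta^i=(0,(-1)^i,0)+O(\lam^2)$. Therefore
$$
\rho\,\partial_x\Delta=\partial_x\psi(\zeta^0)+\partial_x\psi(\zeta^1)+O(\lam^2s),
$$
where the implied constants depend only on $m$ and $\gamma$. The
$x$-component of $\zeta^0-\zeta^1$ equals $2e^{\lam x}+O(\lam^3)$. Hence,
for some point $q$ of the segment joining $\zeta^0(z)$ and
$\zeta^1(z)$,
$$
e^{-\lam x}\Delta=2\,\partial_x\psi(q)+O(s_2+\lam^3s_1).
$$
The oscillation of $\partial_x\psi$ on $B$ is at most $cs_2$.
Subtracting, we obtain
$$
\tilde s_1\leq c(s_2+\lam^2s_1).
$$

Define
$$
N(E)=\lam^2s_0+\lam^{\gamma/2}s_1+s_2+s_3.
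$$
Since $s\leq\lam^{-\gamma/2}N(E)$, our four estimates yield
$$
N(\mathcal{L}E)\leq c\big(\lam s+\lam^{\gamma/2}(s_2+\lam^2s_1)
+\lam^\gamma s+\theta s_3\big)\leq c\lam^{\gamma/2}N(E)\leq\tfrac14N(E)
$$
if $\lam$ is small. Apply this to $E=V-V'$. By (\ref{p3}) and (\ref{G}),
$$
N(T_gV-T_{g'}V')\leq\big(\tfrac14+K\delta\big)N(V-V')+K\|g-g'\|_{r-1},
$$
where $K$ does not depend on $\delta$. This proves (\ref{low}) for small
$\delta$.

Now let $E=V-W$. We have $\|\mathcal{L}E\|_2\leq K\|E\|_2$. In the
estimate of $[D^2\mathcal{L}E]_\gamma$, the seminorm $[D^2E]_\gamma$
arises only from the two terms of the form
$A_j\,D^2E(\zeta^i)(D\zeta^i,D\zeta^i)$. Since $|A_j|\leq c/\lam$ and
$\|D\zeta^i\|_0\leq3\lam$, we get
$$
\|\mathcal{L}E\|_r\leq c\lam^{1+\gamma}[D^2E]_\gamma+K\|E\|_2 .
$$
Take $\lam$ so small that $c\lam^{1+\gamma}\leq1/8$. By the
interpolation inequality for H\"older norms, the last term does not
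exceed $\|E\|_r/8+K'\|E\|_0$ for some $K'$. Thus
$\|\mathcal{L}E\|_r\leq\|E\|_r/4+KN(E)$. Together with (\ref{p2}) and
(\ref{G}), this gives (\ref{high}) for small $\delta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem1}]
Take $\lam$, $\delta$, $N$, and $\UU_0$ from Lemma \ref{lem2}, and put
$\varepsilon=\|g-f\|_r$. By (\ref{G}), $\|V_0-W_0\|_r\leq K\varepsilon$.

Assume that $\|V_j-W_j\|_r\leq\delta$ for all $j<k$. Then $V_k$ is
defined. Iterating (\ref{low}) with $(g',V')=(f,W_j)$, we get
$N(V_j-W_j)\leq K_1\varepsilon$ for $j\leq k$. Iterating (\ref{high}),
we then get
\begin{equation}\label{bound}
\|V_k-W_k\|_r\leq K_2\varepsilon,
\end{equation}
where $K_1$ and $K_2$ do not depend on $k$. Choose $\UU\subset\UU_0$ so
small that $K_2\varepsilon\leq\min(\delta/2,\lam^3)$ and
$\|G_\alpha-\bar G_\alpha\|_1\leq\lam^3$. By induction, (\ref{bound})
holds for all finite $k$.

Since $W_k\to W_\infty$, we have $\|V_k-W_\infty\|_r\leq\delta$ for all
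large $k$. For such $k$, estimate (\ref{low}) with $g'=g$ and
$W=W_\infty$ gives
$$
N(V_{k+2}-V_{k+1})\leq\tfrac12N(V_{k+1}-V_k).
$$
Hence $V_k$ converges in $C^{r-1}$ to a map $V_\infty$. Closed balls of
the H\"older space $C^r$ are closed under uniform convergence, so
(\ref{bound}) holds for $k=\infty$ as well. By (\ref{low}),
$T_gV_\infty=V_\infty$. Statements (a) and (b) now follow from
(\ref{bound}) and (\ref{zeta}).

Finally, let $V_k'$ correspond to $g'\in\UU$. Starting from (\ref{G})
and iterating (\ref{low}), we obtain
$N(V_k-V_k')\leq K\|g-g'\|_{r-1}$ for all finite $k$, and hence for
$k=\infty$. Together with (\ref{zeta}), this gives (c). The proof of
Lemma \ref{lem1}, and with it of Theorem \ref{thm}, is complete.
\end{proof}

\end{document}
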